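\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathscr S}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
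\newcommand{\bk}{\boldsymbol\kappa}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Generalised Kato classes in rank two]{Generalised Kato classes and the
$p$-adic Birch and Swinnerton-Dyer quotient in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be a non-CM elliptic curve of positive even analytic rank, and let $g$
be a cusp form of weight $1$, possibly exotic. We compute the generalised Kato class
attached by Darmon and Rotger to $E$, $g$ and the dual of $g$, in terms of the square
roots of $L(E,\ad^0g,1)$ and of the $p$-adic Birch and Swinnerton-Dyer quotient of $E$.
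When $E(\Q)$ is infinite this proves their non-vanishing conjecture for such triples in
its Selmer form, previously known for theta series of imaginary quadratic fields in
which $p$ splits. We also prove that the $p$-adic iterated integrals of the elliptic
Stark conjecture vanish in rank greater than two when the Artin representation is
irreducible.
\end{abstract}
\maketitle

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N_f$ without complex multiplication, and
write $f$ for its newform. Fix a prime $p\geq7$ of good ordinary reduction such that
\begin{equation}\label{hyp}
\parbox{0.82\textwidth}{$G_\Q\to\mathrm{Aut}(E[p])$ is onto, and no other newform of weight $2$,
trivial character and level dividing $N_f$ is congruent to $f$ modulo a prime above $p$.}
\end{equation}
This discards only finitely many ordinary primes. Put $V_f=V_pE$, let $\Sel(V_f)$ be its
Bloch--Kato Selmer group, and let $\log:\Sel(V_f)\to\Q_p$ be localisation at $p$ followed by the
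formal group logarithm attached to $f$.

Call a cuspidal newform $g$ of weight one \emph{regular} if its level is prime to $pN_f$,
the roots $\alpha_g,\beta_g$ of its Hecke polynomial at $p$ are distinct, and it is not induced from a
real quadratic field in which $p$ splits. Given regular forms $g,h$ with inverse characters
and a choice of test vectors, Darmon and Rotger \cite{DR17} construct a \emph{generalised Kato class}
\[
\kappa(f,g_\alpha,h_\alpha)\in H^1(\Q,V_f\otimes V_g\otimes V_h).
\]
The iterated integral $I_p(f,g_\alpha,h_\alpha)$ of \cite{DLR} is, up to an Euler factor, one of its $p$-adic
logarithms. Set $\rho=\rho_g\otimes\rho_h$. When $L(E,\rho,1)\neq0$ the class is not crystalline, and one can try to
identify it from its singular part at $p$. This is the route taken by Gatti and Rotger \cite{GR},
for theta series and a prime of multiplicative reduction. The classes were however introduced for the
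case $L(E,\rho,1)=0$, where they are Selmer classes and should play the role of Heegner points in rank two.
This is the case we study.

\begin{assumption}\label{ass}
$L(E,s)$ vanishes at $s=1$ to positive even order.
\end{assumption}

Take for $h$ the dual form $g^*$, with $\alpha_h=1/\alpha_g$, so that $\rho=1\oplus\ad^0\rho_g$. Projecting to the
trivial summand, with the normalisation given by Ohta's differentials (see \S\ref{sec:rec}), we get
\[
\kappa_g\in\Sel(V_f)\otimes\bar\Q_p.
\]
Suppose that $L(E,\ad^0g,1)\ne0$. It is conjectured in \cite{DR16} that, for suitable test vectors,
$\kappa_g$ is non-zero precisely in rank two, and that it is then an algebraic multiple of
$\log(Q)P-\log(P)Q$ for a basis $P,Q$ of $E(\Q)\otimes\Q$.

One more invariant is needed to state our result. Assume that $\Sel(V_f)$ has dimension two, with basis $P,Q$. Over
$\Q_p[[s-1]]$, the cyclotomic Selmer complex of $E$ is given by a $2\times2$ matrix $A_E(s)$ with $A_E(1)=0$. We write it in
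bases lifting $(P,Q)$ and the dual basis. Its derivative at $s=1$ is, up to sign, the matrix of the
canonical $p$-adic height \cite[Ch.~11]{Nek}, and its determinant generates the characteristic ideal of the dual
Selmer group. The cyclotomic main conjecture holds for $E$ after inverting $p$ \cite{Ka,BCS}, so that
\begin{equation}\label{Sp}
\sS_p:=\lim_{s\to1}\frac{L_p(E,s)}{\det A_E(s)}\in\Q_p^\times,
\qquad \tfrac12L_p''(E,1)=\sS_p\cdot\Reg_p(P,Q).
\end{equation}
Thus $\sS_p$ is the $p$-adic Birch and Swinnerton-Dyer quotient of $E$, defined in a way that does not require the height to be
non-degenerate.

Call the test vectors \emph{good} if the local invariant trilinear forms do not annihilate them.
Good test vectors always exist (Lemma \ref{good}).

\begin{thmA}
Let $g$ be any regular form of weight one, and suppose that Assumption \ref{ass} holds.
\begin{enumerate}[(i)]
\item If $\dim\Sel(V_f)\neq2$, then $\kappa_g=0$.
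\item If $\Sel(V_f)$ has basis $P,Q$, then
\[
\kappa_g=b_g\cdot\sqrt{\sS_p}\cdot\bigl(\log(Q)P-\log(P)Q\bigr),
\]
where $b_g$ is an \emph{algebraic} number. One has $b_g^2=C_g\cdot L(E,\ad^0g,1)$, where $C_g$ is a product of periods
and local factors which is non-zero exactly for good test vectors.
\end{enumerate}
\end{thmA}

In particular the classes $\kappa_g$, as $g$ ranges over all regular forms, lie on a single $\bar\Q$-line. This is an analogue
in rank two of the theorem of Gross, Kohnen and Zagier. Since a point of infinite order has non-zero logarithm, we
also obtain the following.

\begin{corB}
Suppose moreover that $E(\Q)$ is infinite, that $L(E,\ad^0g,1)\neq0$ and that the test vectors are good. Then
\[
\kappa_g\neq0\iff\dim\Sel(V_f)=2.
\]
If $P,Q\in E(\Q)$ form a basis of $\Sel(V_f)$, then $\kappa_g$ is an algebraic multiple of $\log(Q)P-\log(P)Q$ if and only if
$\sS_p$ is algebraic.
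\end{corB}

Part of the argument applies to arbitrary pairs $(g,h)$, and does not use Assumption \ref{ass}.

\begin{thmC}
Let $g,h$ be regular forms with inverse characters such that $\rho$ is absolutely irreducible and $L(E,\rho,1)=0$. If
$\kappa(f,g_\alpha,h_\alpha)\ne0$, then $\dim\Sel(V_f\otimes\rho)\leq2$. Hence $I_p(f,g_\alpha,h_\alpha)=0$ whenever $\rho$ occurs more than
twice in $E(\bar\Q)\otimes\C$, as the elliptic Stark conjecture of \cite{DLR} predicts.
\end{thmC}

\begin{remark}
For a basis $P,Q$ of $E(\Q)$ modulo torsion, the conjecture of Mazur, Tate and Teitelbaum \cite{MTT}, together with
$\Reg_p\neq0$, gives $\sS_p\in(1-\alpha_f^{-1})^2\Q^\times$, where $\alpha_f$ is the unit root of $f$ at $p$. By Corollary B it therefore implies
the algebraicity predicted in \cite{DR16}, for all $g$ at once. We do not prove that $\sS_p$ is algebraic, nor do we relate
$\kappa_g$ to the complex derivative $L''(E,1)$. The converse of Theorem C also remains open.
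\end{remark}

The idea is to move into rank zero, where the singular part of the class carries information as in
\cite[\S4]{GR}, by deforming $f$ at an auxiliary Taylor--Wiles prime. In \S\ref{sec:tw} we attach height pairings to such
deformations and show, by Chebotarev's theorem, that they can be made non-zero on any given pair of independent classes. In \S\ref{sec:diag} we deform the
diagonal class, and prove Theorems A(i) and C. In \S\ref{sec:ichino} we isolate the factor $L(E,\ad^0g,1)$ by comparing $g\cdot g^*$ with the
diagonal restriction of a Hilbert modular form. In \S\ref{sec:kato} we use Beilinson--Kato elements to pass from the tame direction to the
cyclotomic one, and complete the proof.

The closest earlier results are those of Castella and Hsieh \cite{CH} and Castella \cite{Ca}. They obtain the equivalence in Corollary B for certain theta
series $g$ of an imaginary quadratic field in which $p$ splits, assuming that $E$ has a suitable prime of multiplicative reduction. In \cite{CH} the class is moreover
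expressed through an anticyclotomic $p$-adic $L$-function and a derived height. Those proofs rest on a factorisation along the anticyclotomic
line, which has no counterpart for exotic $g$. For the CM curves $y^2=x^3-Dx$, the $p$-adic Birch and Swinnerton-Dyer quotient is
related to elliptic units and derived Heegner classes in \cite{CF}. Its relation with derivatives of Kato's Euler system is
the subject of \cite{BKS}, and a link between adjoint triple products and Beilinson--Kato elements in odd rank is proposed in \cite{BS}.

The deformations and the limiting process we use are those of Taylor and Wiles \cite{TW}. Taking derivatives at a tame prime is an idea
of Mazur and Tate \cite{MT}, which appears for weight one forms in \cite{HV}. Our pairings are Bockstein pairings in the sense of
\cite{Nek}, and Lemma \ref{rubin} is modelled on a formula of Rubin \cite{Ru}.

\section{Tame deformations of $E$ and their height pairings}\label{sec:tw}

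Fix an isomorphism $\C\cong\bar\Q_p$ and a sufficiently large finite extension $F/\Q_p$, with ring of integers $\cO$. Scalars are extended to $F$
when needed. Put $T=T_pE$, denote the Weil pairing by $v\wedge w$, and let $0\to T^+\to T\to T^-\to0$ be the ordinary filtration, with
$T^-$ unramified. We write $G_\ell$ for a decomposition group at $\ell$.

\subsection{The deformations}\label{sec:def}
Let $H$ be a finite compositum of abelian number fields and of fields cut out by two-dimensional Artin representations. Let $S$ be a finite set of
primes containing those that divide $pN_f$ or ramify in $H$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$.

Call $\sigma\in G_S$ \emph{admissible} if it fixes $H(\mu_{p^\infty})$ and acts on $E[p]$ with distinct eigenvalues in $\F_p$. These eigenvalues
have product $1$, so they differ from $\pm1$. The composition factors of $\Gal(H/\Q)$ are cyclic or $A_5$, and $p\geq7$. Hence the Galois group of
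$H(\mu_{p^\infty})$ maps onto $\mathrm{SL}_2(\F_p)$, and admissible elements exist.

Fix an admissible $\sigma$. Choose distinct primes $q=q_n\notin S$ and Frobenius elements $\Fr_q\in G_S$ which converge to $\sigma$ and agree with
$\sigma$ on $H(E[p^n])$. Then $q\equiv1\pmod{p^n}$. Write $G_n=G_{S\cup\{q\}}$, let $\Delta_n$ be the quotient of $\F_q^\times$ of order
$p^n$, and use a generator to identify
\[
\Lambda_n:=\Z_p[\Delta_n]=\Z_p[[t]]/((1+t)^{p^n}-1).
\]
Fix a non-principal ultrafilter on the set of all $n$. A sequence of elements of $\Z_p$-modules tensored with $\Q_p$ is \emph{bounded} if one power of
$p$ makes all its terms integral. By compactness, a bounded sequence in $\Lambda_n\otimes F$ has a limit in $F[[t]]$ along the ultrafilter. Limits respect sums and
products. So a polynomial identity between bounded sequences passes to the limit as soon as it holds at every character of every $\Delta_n$.

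Let $I\subset\GL_2(\Q_q)$ be an Iwahori subgroup and let $I_n$ be the kernel of the map $I\to\Delta_n$ given by the ratio of the diagonal entries.
Let $X_n/\Q$ be the modular curve of level $\Gamma_0(N_f)$ away from $q$ and $I_n$ at $q$. Define $\T_n$ to be the summand of the $p$-adic Tate module of its Jacobian on which,
modulo the maximal ideal, the good Hecke operators have the eigenvalues of $f$ and $U_q$ is a chosen eigenvalue of $\sigma$.

Up to a twist by a character with values in $\Delta_n$, this is the module of Taylor and Wiles. The following properties are standard; see \cite{TW} and \cite[\S4.3]{DDT}.
The rank in (T1) is two because of \eqref{hyp}.
\begin{enumerate}[(T1)]
\item $\T_n$ is a $\Lambda_n[G_n]$-module, free of rank two over $\Lambda_n$, with cyclotomic determinant. Pushing forward to Iwahori level
identifies $\T_n/t$ with the corresponding summand of $T_pJ_0(N_fq)$, which is isomorphic to $T$.
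\item The Hecke operators $T_\ell$ act through elements $\mathbf a_\ell\in\Lambda_n$. The specialisation of $\T_n$ at a character $\chi\ne1$ of
$\Delta_n$ is attached to a newform $f_\chi$ of weight $2$ on $\Gamma_0(N_fq^2)$.
\item As a $G_q$-module, $\T_n$ is a sum of two characters, each mapping inertia onto $\Delta_n$.
\item At $p$, the module $\T_n$ comes from an ordinary $p$-divisible group over $\Z_p$. The pieces $\T_n^\pm$ of its filtration are free of
rank one, and Frobenius acts on $\T_n^-$ through a lift $\boldsymbol\alpha\in\Lambda_n$ of $\alpha_f$.
\end{enumerate}

Let $\Omega_n$ be the corresponding summand of $H^0(X_{n/\Z_p},\Omega^1)$. The Hodge--Tate map identifies it with $\T_n^-$ over $W(\bar\F_p)$, so it is free of rank one.
Fix a basis lifting $f$. We use it to regard the dual exponential and the logarithm of $\T_n$ as taking values in $\Lambda_n[1/p]$. The group $H^1(\Q_p,\T_n^+)$
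consists of the $\Z_p$-points of a formal group, so $\log$ maps it into $\Lambda_n$.

\subsection{Bockstein pairings}\label{sec:bock}
Let $W$ be an absolutely irreducible $F$-representation of $\Gal(H/\Q)$ with a non-degenerate invariant symmetric form. Choose a stable lattice $W^\circ$ on which the form is integral, and put
\[
V=V_f\otimes W,\qquad \cT=T\otimes W^\circ.
\]
By purity, $H^i(\Q_\ell,V)=0$ for all $i$ and all $\ell\neq p$, and $H^1_f(\Q_p,V)=H^1(\Q_p,V^+)$. We may thus represent the classes $y\in\Sel(V)$, linearly in $y$, by cocycles such that
\[
y(G_p)\subset V^+,\qquad y|_{G_\ell}=dw_\ell\quad(\ell\neq p),
\]
with unique $w_\ell\in V$. At $q$ we have $w_q=(\Fr_q-1)^{-1}y(\Fr_q)$, and $\Fr_q-1$ is invertible on $\cT$. Hence, after scaling by a power of $p$ independent of $n$, the
cocycle $y$ and the $w_\ell$ for $\ell\in S\cup\{q\}$ are integral. All our formulas are bilinear, and we make such scalings without further comment.

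For a $G_n$-module $Y$ with a $G_p$-quotient $Y\to Y^-$, $a\mapsto\bar a$, the Selmer complex is
\[
C^i(Y)=C^i(G_n,Y)\oplus C^{i-1}(G_p,Y^-),\qquad d(a,b)=(da,\bar a-db).
\]
One has $H^1(C(V))=\Sel(V)$. Let $(a,b)$ be a $2$-cocycle in $C(\cT/p^n)$. Since $H^3(G_n,\mu_{p^n})=0$, we can write $a\cup y=de$. Set
\begin{equation}\label{PT}
[(a,b),y]=\inv_p(e-b\cup y)+\sum_{\ell\in S\cup\{q\},\ \ell\ne p}\inv_\ell(e-a\cup w_\ell)\in\cO/p^n.
\end{equation}
This is independent of $e$ by global reciprocity, and vanishes on coboundaries. It is the Poitou--Tate pairing, which identifies $H^2(C(V))$ with the
dual of $\Sel(V)$.

Choose a basis of $\T_n$ adapted to $\T_n^+$ and lifting a fixed basis of $T$. Modulo $(p^n,t^2)$, the group $G_n$ acts by $1+t\xi_t$ times its action on $T$,
where $\xi_t\in Z^1(G_n,\End(T/p^n))$ has trace zero. Let $\xi_u$ be the scalar cocycle $G_n\to\Gal(\Q(\mu_q)/\Q)\to\Delta_n\cong\Z/p^n$.
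On $G_p$, both cocycles preserve $T^+$ and have unramified diagonal entries.

The Bockstein map of the first order deformation given by $\xi_\ast$ sends $(x,0)$ to $(\xi_\ast\cup x,0)$. For $x,y\in\Sel(V)$ define
\[
\langle x,y\rangle_\ast=\lim_n\,[(\xi_\ast\cup x,0),y]\in F,\qquad\ast\in\{t,u\}.
\]

For $\bx\in H^1(\Q_p,\T_n\otimes W)$ and $\by\in H^1(\Q_p,\T_n^+\otimes W)$, let $(\bx,\by)_p\in\Lambda_n\otimes F$ be the local Tate pairing. It depends only on the image
$\partial_p\bx$ of $\bx$ in $H^1(\Q_p,\T_n^-\otimes W)$. For trivial $W$ it equals $\exp^*(\bx)\log(\by)$.

\begin{lemma}\label{rubin}
Let $x,y\in\Sel(V)$, and suppose that $\res_py\in H^1(\Q_p,V_f^+\otimes W')$ for a $G_p$-stable subspace $W'\subset W$.
\begin{enumerate}[(i)]
\item The class $\res_py$ has a bounded sequence of lifts $\by_n\in H^1(\Q_p,\T_n^+\otimes W')$.
\item If $\bx_n\in H^1(G_n,\T_n\otimes W)$ is a bounded sequence of lifts of $x$, then
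\[
\lim_n(\bx_n,\by_n)_p=-\langle x,y\rangle_t\,t+O(t^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The obstruction to an integral lift lies in $H^2(\Q_p,t\T_n^+\otimes(W'\cap W^\circ))$. By local duality this group is killed by the determinant of $\Fr_p-1$ on
$\T_n^+(-1)\otimes W'$. The augmentation of that determinant is independent of $n$, and it is non-zero because $\alpha_f$ is not a root of unity. This proves (i).

For (ii), represent $\bx_n$ modulo $(p^n,t^2)$ by $x+tx_1$. The cocycle condition reads $dx_1=-\xi_t\cup x$. Thus $(\xi_t\cup x,0)$ is cohomologous to $(0,\bar x_1)$, and
\eqref{PT} gives the value $-\inv_p(\bar x_1\cup y)$. On the other hand $\partial_p\bx_n\equiv t\bar x_1$, so $(\bx_n,\by_n)_p\equiv t\inv_p(\bar x_1\cup y)$.
\end{proof}

\subsection{Non-degeneracy}

\begin{proposition}\label{nondeg}
The pairing $\langle\ ,\ \rangle_t$ is alternating. If $x,y\in\Sel(V)$ are linearly independent, there is an admissible $\sigma$ for which
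\[
\langle x,y\rangle_t\neq0\qquad\text{and}\qquad\langle x,x\rangle_u\neq0.
\]
\end{proposition}

\begin{proof}
Put $B=V_f\otimes V_f$, and let $\mu:V\otimes V\to B$ be the contraction of the two factors $W$. An endomorphism $X$ of $V_f$ gives the linear form $X(v\otimes w)=Xv\wedge w$ on $B$.
This identifies $B$ with the Tate dual of $\End V_f$. Now $H^1_f(\Q,\End V_f)=0$, by class field theory for the scalars and by \cite{DFG} for the trace zero part. Poitou--Tate duality then shows that
\begin{equation}\label{surj}
H^2(G_S,B)\hookrightarrow\bigoplus_{\ell\in S}H^2(\Q_\ell,B),\qquad
H^1(G_S,B)\twoheadrightarrow\bigoplus_{\ell\in S}H^1(\Q_\ell,B)/H^1_f(\Q_\ell,B).
\end{equation}
Set $B^{++}=V_f^+\otimes V_f^+$ and $B^+=V_f^+\otimes V_f+V_f\otimes V_f^+$, so that $B^+/B^{++}\cong F(1)^2$.

\emph{Step 1: a cochain independent of $\sigma$.} Let $x,y$ be any Selmer classes, and form $x\cup y\in Z^2(G_S,B)$ by means of $\mu$. At $\ell\ne p$ it equals $-d(x\cup w_\ell)$.
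At $p$ it takes values in $B^{++}$, and $H^2(\Q_p,B^{++})=0$, so it equals $dz_p$ with $z_p$ valued in $B^{++}$. By \eqref{surj} there is $z\in C^1(G_S,B)$ with
\[
dz=x\cup y
\]
such that the local cocycles $z+x\cup w_\ell$ and $z-z_p$ have classes in $H^1_f$.

For $\ell\neq p$ we have $H^1_f(\Q_\ell,B)=0$ by purity. At $p$, the group $H^1_f(\Q_p,B)$ is the image of $H^1_f(\Q_p,B^+)$, since both are images under the exponential map of the same
tangent space. So $z-z_p$ is cohomologous to a $B^+$-valued cocycle $c$ whose image in $H^1(\Q_p,F(1))^2$ comes from units. After one scaling, all these cochains and coboundaries are integral.

\emph{Step 2: the pairing is concentrated at $q$.} Let $\xi=\xi_\ast$. In \eqref{PT} we may take $e=-\xi\cup z$, and then
\begin{equation}\label{loc}
-[(\xi\cup x,0),y]=\inv_p(\xi\cup z)+\sum_{\ell\ne p}\inv_\ell\bigl(\xi\cup(z+x\cup w_\ell)\bigr).
\end{equation}
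The terms with $\ell\in S\smallsetminus\{p\}$ vanish by Step 1. As $\xi|_{G_p}$ preserves $T^+$, it annihilates $B^{++}$. The term at $p$ is therefore the pairing of the unramified diagonal of $\xi$ with the
unit classes given by $c$, and it vanishes too.

Let $X_u=1$, and let $X_t$ act by $1$ and $-1$ on the two eigenlines of $\sigma$ in $T$. By (T3) and the definition of $\xi_u$, the cocycle $\xi_\ast|_{G_q}$ is cohomologous to $\xi_0X_\ast$, where
$\xi_0:G_q\to\Z/p^n$ is a homomorphism that is onto on inertia. The cocycle $z+x\cup w_q$ is unramified. Hence the term at $q$ is a unit times the value of $X_\ast(z+x\cup w_q)$ at $\Fr_q$.
In the limit, after fixing a basis of $\Z_p(1)$,
\begin{equation}\label{Z}
\langle x,y\rangle_\ast\in\Z_p^\times\cdot X_\ast\bigl(Z(\sigma)\bigr),\qquad
Z(\sigma)=z(\sigma)+\mu\bigl(x(\sigma),\sigma(\sigma-1)^{-1}y(\sigma)\bigr).
\end{equation}

\emph{Step 3: alternation.} Since $\xi_t$ has trace zero, it factors through the symmetric quotient of $B$. Formula \eqref{loc} holds for any primitive $z$ of $x\cup y$ in that quotient.
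For $x=y$ take $z(\gamma)=-\frac12\mu(x(\gamma),x(\gamma))$. Then $z|_{G_p}$ is $B^{++}$-valued and $z+x\cup w_\ell=\frac12d\mu(w_\ell,w_\ell)$ for all $\ell\neq p$, including $q$. So $\langle x,x\rangle_t=0$.

\emph{Step 4: moving $\sigma$.} Let $N\subset G_S$ be the subgroup fixing $H(E[p^\infty])$. By Serre's open image theorem, $G_S/N$ has a central element acting on $V$ by a scalar other than $1$. Hence
$H^1(G_S,V)$ injects into $\mathrm{Hom}(N,V)$. Also $V$ is absolutely irreducible. If $x,y$ are independent, it follows that the values of $(x,y)$ on $N$ span $V\oplus V$.

The cocycles $x$ and $y$ vanish on $[N,N]$. The relation $dz=x\cup y$ shows that $z$ is a homomorphism on $[N,N]$, that $Z(\gamma\sigma)=Z(\sigma)+z(\gamma)$ for $\gamma\in[N,N]$, and that
\[
z([\gamma_1,\gamma_2])=\mu(x(\gamma_2),y(\gamma_1))-\mu(x(\gamma_1),y(\gamma_2))\qquad(\gamma_1,\gamma_2\in N).
\]
Suppose that $X_t\circ z$ vanished on $[N,N]$. By bilinearity we could evaluate the right-hand side at $(v,0)$ and $(0,v')$, and find $X_t\mu(v,v')=0$ for all $v,v'\in V$. This is absurd.

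For the pair $(x,x)$, applying $X_u$ to the right-hand side gives twice the symplectic pairing of $x(\gamma_2)$ and $x(\gamma_1)$. This is not identically zero either.

We have found two non-zero homomorphisms $[N,N]\to F$. Choose $\gamma$ on which neither vanishes. The elements $\gamma^m\sigma$ are admissible and have the same $X_t$.
Both quantities $X_\ast(Z(\gamma^m\sigma))$ are non-constant affine functions of $m$. By \eqref{Z}, all but at most two integers $m$ will do.
\end{proof}

\section{Diagonal classes and Selmer groups associated to $(f,g,h)$}\label{sec:diag}

\subsection{The reciprocity law}\label{sec:rec}
Let $g,h$ be regular forms with inverse characters, and let $M\geq5$ be a multiple of the three levels which is prime to $p$. \emph{Test vectors} consist of $\bar\Q$-linear combinations $\breve g,\breve h$
of the forms $g(dz)$, $h(dz)$ of level $M$, and of a $\bar\Q$-linear combination $\phi$ of the degeneracy maps $X_1(M)\to X_0(N_f)$. For a cusp form $\theta$ of weight $2$ and level $M$, let $\phi_f(\theta)$ be
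the coefficient of $f$ in $\phi_*\theta$. Write $V_g^+$ for the $\beta_g$-eigenline of Frobenius in $V_g$, and $\omega_g$ for Ohta's functional on $D_{\rm dR}(V_g^+)$ attached to $g_\alpha$. The same notation applies to $h$.

We use the construction of the diagonal class in \cite{BSV}; see also \cite{DR17}. Let $Y$ be the open modular curve of level $\Gamma_1(M)\cap\Gamma_0(p)$. One starts from an integral section
$\mathbf{Det}$ of a tensor product of three sheaves of functions on the $p$-adic Tate module of the universal elliptic curve. It is pushed forward along $Y\to Y^3$, and then sent to Galois cohomology by the
Hochschild--Serre and K\"unneth maps. Finally each factor is projected to its ordinary part. In weights $(2,1,1)$ the first factor is, integrally, the ordinary part of $H^1(\bar Y,\Z_p(1))$. We push it down to level $M$ and
apply $\phi$. The other two factors are mapped to $V_g$ and $V_h$ by the degeneracy maps dual to $\breve g$ and $\breve h$. The result is $\kappa(f,g_\alpha,h_\alpha)$.

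We need the reciprocity law with $f$ replaced by an arbitrary $p$-ordinary newform $\varphi$ of weight $2$, trivial character and level prime to $p$.

\begin{theorem}[Darmon--Rotger, Bertolini--Seveso--Venerucci]\label{rec}
For every such $\varphi$ and all test vectors, $\partial_p\kappa(\varphi,g_\alpha,h_\alpha)$ lies in $H^1(\Q_p,V_\varphi^-\otimes V_g^+\otimes V_h^+)$, and
\[
(\omega_g\otimes\omega_h)\bigl(\exp^*\partial_p\kappa(\varphi,g_\alpha,h_\alpha)\bigr)=R(\alpha_\varphi)\,\phi_\varphi(\breve g\breve h)\cdot\varphi.
\]
Here $R\in\bar\Q(X)$ depends only on $p$ and on the Hecke roots of $g$ and $h$ at $p$, and it has neither a zero nor a pole at $\alpha_\varphi$.
\end{theorem}

This combines the balanced local condition and \cite[Theorem A]{BSV} with the interpolation property of the $\varphi$-dominant $p$-adic $L$-function. The identity is stated there after pairing with classes
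$\eta_{\breve\varphi}$, and these span the dual of the $\varphi$-isotypic space. Up to a monomial, $R$ is a quotient of products of factors $1-X^{-2}$, $1-pX^{-2}$ and $1-\zeta p^jX^{\pm1}$, with $\zeta$ a root of unity and $j\in\Z$.
None of them vanishes at a $p$-adic unit of complex absolute value $\sqrt p$.

If $L(E,\rho,1)=0$, then $\phi_f(\breve g\breve h)=0$ by \cite{HK}, and so $\kappa(f,g_\alpha,h_\alpha)$ is a Selmer class.

For $h=g^*$ and $\alpha_h=1/\alpha_g$, the invariant pairing $V_g\otimes V_h\to F$ is non-zero on $V_g^+\otimes V_h^+$. We scale it so that it induces $\omega_g\otimes\omega_h$ on that line. This is the projection
which defines $\kappa_g$.

\subsection{Deforming the class}\label{sec:deform}
From now on $H$ contains the fields cut out by $\rho_g$ and $\rho_h$, and $S$ contains the primes dividing $M$. Then $g$ and $h$ have trivial character at $q=q_n$, and $a_q(g)=a_q(h)=2$.
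Put $a=a_q(f)$.

The level structure $\Gamma_0(q^2)$ is the compact stabiliser $U$ of a path $v_0,v_1,v_2$ in the tree of $\GL_2(\Q_q)$. Let $v'$ be a third neighbour of $v_1$, and take for $I$ the Iwahori subgroup of the edge $(v',v_1)$.
An element of $U\cap I$ fixes three lines modulo $q$, hence is scalar modulo $q$. Therefore $U\cap I\subset I_n$. Pull back from level $U$ to level $U\cap I$, push forward to $X_n$, and project to the summand of \S\ref{sec:def}.
This defines an integral map
\[
\Xi_n:H^1(\bar Y_0(N_fq^2),\Z_p(1))\longrightarrow\T_n,
\]
and a compatible map from regular differentials to $\Omega_n\cong\Lambda_n$.

For a vertex $v$, let $f_v$ be the corresponding degeneracy map to level $N_f$, followed by projection to $T$. The isomorphism $\T_n/t\cong T$ is a combination of $f_{v'}$ and $f_{v_1}$ which is an eigenvector of $U_q$.
Neither of these two maps is an eigenvector modulo $p$, so we may take the isomorphism to be $f_{v'}+bf_{v_1}$ with $b\in\Z_p$. The $U$-translates of $v'$ are the $q-1$ neighbours of $v_1$ other than $v_0$ and $v_2$. Summing over them gives
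\begin{equation}\label{sharp}
\Xi_n\bmod t=f^\sharp:=\bigl(a+(q-1)b\bigr)f_{v_1}-f_{v_0}-f_{v_2}.
\end{equation}

\begin{lemma}\label{tree}
Let $\tau$ be an invariant trilinear map on three representations of $\mathrm{PGL}_2(\Q_q)$. Let $f_v,g_v,h_v$ be the translates of three spherical vectors, and suppose that their sums over the neighbours of $v$ are
$af_v$, $2\sqrt q\,g_v$ and $2\sqrt q\,h_v$. Then
\[
q(q+1)\,\tau(f^\sharp,g_{v_0},h_{v_2})=e_n\,\tau(f_{v_0},g_{v_0},h_{v_0}),
\]
where $e_n=(a+(q-1)b)(4q-a)-2(3q-1)$. This number is a $p$-adic unit.
\end{lemma}

\begin{proof}
Write $\tau_{ijk}=\tau(f_{v_i},g_{v_j},h_{v_k})$. Summing over the vertices at distance one or two from a given vertex, we find
\[
(q+1)\tau_{100}=a\tau_{000},\quad(q+1)\tau_{101}=2\sqrt q\,\tau_{000},\quad q(q+1)\tau_{002}=q(q+1)\tau_{202}=(3q-1)\tau_{000}.
\]
Summing the third variable over the neighbours of $v_1$ gives $q\tau_{102}+\tau_{100}=2\sqrt q\,\tau_{101}$. Hence $q(q+1)\tau_{102}=(4q-a)\tau_{000}$, and the formula follows.
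Finally $e_n\equiv-(a-2)^2\pmod{p^n}$, and $a\not\equiv2\pmod p$ because $\sigma$ is admissible.
\end{proof}

Put $\Phi_n=e_n^{-1}\,\Xi_n\circ\phi$, a map defined in level $\Gamma_1(M)\cap\Gamma_0(q^2)$, and set
\[
\cI_n=\Phi_n\bigl(q\,\breve g(z)\breve h(q^2z)\bigr)\in\Lambda_n\otimes F.
\]
This sequence is bounded, by the $q$-expansion principle. Its augmentation is $\phi_f(\breve g\breve h)$, by Lemma \ref{tree}.

\begin{proposition}\label{lift}
The class $\kappa(f,g_\alpha,h_\alpha)$ has a bounded sequence of lifts $\bk_n\in H^1(G_n,\T_n\otimes V_g\otimes V_h)$ such that
\[
\partial_p\bk_n\in H^1(\Q_p,\T_n^-\otimes V_g^+\otimes V_h^+),\qquad(\omega_g\otimes\omega_h)(\exp^*\partial_p\bk_n)=R(\boldsymbol\alpha)\,\cI_n.
\]
\end{proposition}

\begin{proof}
The construction of \S\ref{sec:rec} gives a class $\kappa_{U'}$ for every level structure $U'$ at $q$. The section $\mathbf{Det}$ is compatible with pull-back, so for $U''\subset U'$ the push-forward of $\kappa_{U''}$
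is $[U':U'']\kappa_{U'}$. An isogeny of $q$-power degree multiplies $\mathbf{Det}$ by a power of $q$. Thus the classes $\mathrm{vol}(U')\kappa_{U'}$ define a trilinear map on the spaces of projections to
$V_f$, $V_g$ and $V_h$, which is invariant under $\GL_2(\Q_q)$ once the actions are normalised unitarily.

Define $\bk_n$ by applying $\Phi_n\otimes g_{v_0}\otimes h_{v_2}$ to $\kappa_U$. Here $g_v$ and $h_v$ are the normalised degeneracy maps at $q$, followed by the fixed projections of level $M$. The class $\kappa_U$, the
degeneracy maps at $q$ and $\Xi_n$ are integral, and $e_n$ is a unit. The only denominators come from level $M$, so the sequence is bounded. Since $U$ has index $q(q+1)$ in $\GL_2(\Z_q)$, formula \eqref{sharp} and Lemma \ref{tree}
show that $\bk_n$ lifts $\kappa(f,g_\alpha,h_\alpha)$.

The last two assertions can be checked at each character $\chi$ of $\Delta_n$. There they are Theorem \ref{rec} in level $Mq^2$, for $f_\chi$ (with $f_1=f$) and the test vectors
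$\chi\circ\Phi_n$, $\breve g(z)$ and $q\breve h(q^2z)$. Passing from $\Gamma_0(q^2)$ to $\Gamma_1(q^2)$ multiplies both sides by the same degree.
\end{proof}

\subsection{A bound for the Selmer group}
Let $W$ be a quotient of $V_g\otimes V_h$ of the kind considered in \S\ref{sec:bock}, and let $W_0\subset W$ be the image of the line $V_g^+\otimes V_h^+$. Localisation at $p$ gives a map
\[
\lambda:\Sel(V_f\otimes W)\longrightarrow H^1(\Q_p,V_f^+\otimes W/W_0^\perp),
\]
whose target has dimension at most one.

\begin{theorem}\label{bound}
Suppose that $L(E,\rho,1)=0$ and that the image $\kappa$ of $\kappa(f,g_\alpha,h_\alpha)$ in $\Sel(V_f\otimes W)$ is non-zero. Then $\ker\lambda\subset F\kappa$. In particular $\dim\Sel(V_f\otimes W)\leq2$.
\end{theorem}

\begin{proof}
Let $y\in\ker\lambda$, and lift $\res_py$ by Lemma \ref{rubin}(i) with $W'=W_0^\perp$. By Proposition \ref{lift} we have $(\bk_n,\by_n)_p=0$. Lemma \ref{rubin}(ii) gives $\langle\kappa,y\rangle_t=0$.
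This holds for every admissible $\sigma$, so $y\in F\kappa$ by Proposition \ref{nondeg}.
\end{proof}

\begin{proof}[Proof of Theorems C and A(i)]
For Theorem C take $W=V_g\otimes V_h$. Its last assertion follows because $I_p(f,g_\alpha,h_\alpha)$ is a multiple of a logarithm of the class, by \cite[Theorem A]{BSV}. No exceptional factor occurs, since $p\nmid N_f$.

For Theorem A take $W$ trivial, so that $\ker\lambda=\ker\log$. The dimension of $\Sel(V_f)$ is even, by Assumption \ref{ass} and the parity theorem \cite{DD}. Hence
\begin{equation}\label{strict}
\kappa_g\ne0\quad\Longrightarrow\quad\dim\Sel(V_f)=2\ \text{ and }\ \ker\log=F\kappa_g.
\end{equation}
This contains Theorem A(i).
\end{proof}

\section{A special value formula for the adjoint triple product}\label{sec:ichino}

In the rest of the paper $h=g^*$, $\alpha_h=1/\alpha_g$, and Assumption \ref{ass} is in force. The square of $\cI_n(\chi)$ is proportional to $L(f_\chi,1)L(f_\chi,\ad^0g,1)$.
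We now produce a second bounded sequence which involves the same adjoint factor.

Let $\pi_f,\pi_g,\pi_h$ be the unitary automorphic representations attached to our forms, and let $\omega$ be the central character of $\pi_g$. At each place the space of invariant trilinear forms on their product has
dimension at most one \cite{Pr}. The test vectors are \emph{good} if the product of these forms over the primes $\ell\mid M$ does not vanish on them.

\begin{lemma}\label{good}
Good test vectors exist in a suitable level $M$.
\end{lemma}

\begin{proof}
As the levels of $f$ and $g$ are coprime, at each $\ell$ one of the three representations is an unramified principal series. The trilinear form is then the Rankin--Selberg integral of a section of that representation
against Whittaker functions of the other two. Take the latter to be the $\ell$-depleted vectors, whose Kirillov function is the characteristic function of $\Z_\ell^\times$. Take the $\Gamma_0(\ell^m)$-invariant
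section supported on the product of the Borel subgroup and $\Gamma_0(\ell^m)$. For large $m$ the integral is a non-zero volume. All three vectors are combinations of images of new vectors under degeneracy maps.
\end{proof}

The root number of $E$ is $+1$. By \cite{FH} there is thus a real quadratic field $K$, of discriminant $D$ and character $\chi_K$, such that
\[
\text{every prime dividing $Mp$ splits in $K$,}\qquad L(E,\chi_K,1)\neq0.
\]
Enlarge $H$ and $S$ so that $K\subset H$. Then $q$ also splits in $K$.

The base change $\Pi$ of $\pi_g$ to $K$ is cuspidal, because $\rho_g$ is unramified at $D$. It is generated by a holomorphic Hilbert modular form of weight $(1,1)$. For $\Psi$ in $\Pi$ or in $\pi_g\boxtimes\pi_g$, put
\[
\Psi^\flat(x)=\Psi(x)\,\omega^{-1}(\det x),\qquad x\in\GL_2(\A_\Q).
\]
Write $\breve g\breve h=\Psi^\flat$ with $\Psi=\breve g\otimes(\breve h\cdot\omega\circ\det)$. At a place that splits in $K$, the two representations have the same local component. Let $\Psi_K\in\Pi$ be the vector whose Whittaker function
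\begin{itemize}
\item agrees with that of $\Psi$ at the places dividing $Mp\infty$;
\item is at $\ell\mid D$ a $\GL_2(\Z_\ell)$-invariant function $W_\ell$ with algebraic values, to be chosen below;
\item is the normalised spherical function at all other places.
\end{itemize}
Then $\Psi_K^\flat$ is a cusp form of weight $2$ and level $M$. Let $\Psi_{K,n}$ be obtained from $\Psi_K$ by replacing its component at $q$ with $g_{v_0}\otimes g_{v_2}$. Set
\[
\mathcal A=\phi_f(\Psi_K^\flat)\in\bar\Q,\qquad\cI_n^K=\Phi_n(\Psi_{K,n}^\flat)\in\Lambda_n\otimes F.
\]
Each Fourier coefficient of $\Psi_{K,n}^\flat$ is a finite sum of Fourier coefficients of $\Psi_{K,n}$. These lie in a fixed number field and have bounded denominators, since the factor at $q$ contributes integers.
So $\cI_n^K$ is bounded. Its augmentation is $\mathcal A$, by Lemma \ref{tree}.

\begin{proposition}\label{ichino}
One can choose the $W_\ell$, and a rational function $J$ over $\bar\Q$ in variables $(a_\ell)_{\ell\mid D}$, independently of $n$ and with the following properties.
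\begin{enumerate}[(i)]
\item $J$ is regular whenever $a_\ell\in[-2\sqrt\ell,2\sqrt\ell]$, and it is non-zero at the eigenvalues of $f$.
\item For every character $\chi\neq1$ of $\Delta_n$,
\[
\cI_n(\chi)^2\,J(f_\chi)\,L(f_\chi,\chi_K,1)=\cI_n^K(\chi)^2\,L(f_\chi,1).
\]
\item $\mathcal A^2=C\cdot L(E,\ad^0g,1)$, where $C\ne0$ if and only if the test vectors are good.
\end{enumerate}
\end{proposition}

\begin{proof}
The functional $\chi\circ\Phi_n$ on forms of weight $2$ is given by integration against a vector of $\pi_{f_\chi}$ which is spherical outside $Mq$. So $\cI_n(\chi)$ and $\cI^K_n(\chi)$ are trilinear periods
for the algebras $\Q^3$ and $K\times\Q$, with the \emph{same} vector in $\pi_{f_\chi}$. The twist by $\omega^{-1}$ is absorbed by extending it to a Hecke character of $K$. The two Asai representations, twisted by
$\omega^{-1}$, are $\ad^0\rho_g\oplus1$ and $\ad^0\rho_g\oplus\chi_K$.

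Ichino's formula \cite[Theorem 1.1]{Ich} expresses the square of each period through the central $L$-value and normalised local integrals of matrix coefficients. Define the local pairings in the Whittaker models.
The formula for the Petersson pairing in terms of these \cite[Proposition 6]{Wa85} then cancels the adjoint $L$-value and the zeta value of the cubic algebra. What remains in the two cases is a pair of constants with algebraic ratio.

The local integrals in the two formulas are identical at every place that splits in $K$, and equal to $1$ at inert places. Hence
\begin{equation}\label{two}
\cI_n(\chi)^2=L(f_\chi,1)\,\mathcal X,\qquad\cI^K_n(\chi)^2=L(f_\chi,\chi_K,1)\,J(f_\chi)\,\mathcal X.
\end{equation}
Here $\mathcal X$ is the product of $L(f_\chi,\ad^0g,1)$, a non-zero constant and the common local integrals. The factor $J$ is a non-zero algebraic constant times the product of the normalised local integrals for $\Pi$ at the primes $\ell\mid D$.
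This gives (ii).

Let $\ell\mid D$. By the Cartan decomposition the local integral is $\sum_{m\geq0}P_m(a_\ell)c_m$, where
\[
\sum_mP_m(a_\ell)X^m=\frac{1-X^2}{1-a_\ell X+\ell X^2}
\]
and $c_m\in\bar\Q$ is the value at $\mathrm{diag}(\ell^m,1)$ of the twisted matrix coefficient of $W_\ell$. Now $\Pi_\ell$ is a principal series induced from characters of finite order. So for large $m$ the sequence $c_m$ is a combination of sequences
$m^jr^m$, with $r$ algebraic and $|r|=\ell^{-1}$. The sum is therefore a rational function of $a_\ell$ over $\bar\Q$, whose denominator is a product of factors $1-a_\ell r+\ell r^2$. These do not vanish in the range of (i).
The normalising Euler factors are also rational in $a_\ell$, and finite and non-zero in that range.

Since $\pi_{f,\ell}$ is a principal series, there is a non-zero invariant form on $\Pi_\ell\otimes\pi_{f,\ell}\otimes\omega^{-1}$, unique up to scalars \cite{Pr}. For tempered representations the local integral is a
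non-zero multiple of its square \cite{Wa12}. The spherical vector generates $\pi_{f,\ell}$, so it pairs non-trivially with some $W_\ell$ taking algebraic values. We may average $W_\ell$ over $\GL_2(\Z_\ell)$. This proves (i).

For (iii), apply the second formula of \eqref{two} to $f$ in level $M$. The archimedean integral in weights $(2,1,1)$ is non-zero \cite{HK}. The integrals at $\ell\mid M$ give a non-zero multiple of the square of the
product of the local trilinear forms.
\end{proof}

\section{A formula for $\kappa_g$ in terms of Beilinson--Kato elements}\label{sec:kato}

Assume now that $\Sel(V_f)$ has basis $P,Q$, and put
\[
x_0=\log(Q)P-\log(P)Q.
\]
If $x_0=0$, then $\kappa_g=0$ by \eqref{strict}, and Theorem A(ii) holds with $b_g=\mathcal A$. So suppose that $x_0\neq0$. Then $x_0$ spans $\ker\log$. Fix $y\in\Sel(V_f)$ with $\log y\neq0$.
We write $\sim$ for equality up to a factor in $\bar\Q^\times$.

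\subsection{Beilinson--Kato elements}
Choose a rational number $r$, of denominator $A$, such that the class $\delta$ of the path $\{r,\infty\}$ has non-zero projection to the plus part of $H^1(E(\C),\Q)$.
Enlarge $H$ and $S$ so that $\mu_A\subset H$ and $S$ contains the primes dividing $A$. Fix integers $c,d>1$ which are prime to $S$ and congruent to $1$ modulo $6pADN_f$.

Only now do we fix $\sigma$. By Proposition \ref{nondeg} we can arrange that
\begin{equation}\label{generic}
\langle x_0,y\rangle_t=\log(y)\langle P,Q\rangle_t\neq0,\qquad\langle x_0,x_0\rangle_u\neq0.
\end{equation}
The equality holds because $\langle\ ,\ \rangle_t$ is alternating. Fix lifts $\by_n$ of $\res_py$ as in Lemma \ref{rubin}.

Let $S'=S\cup\{q\}$. Kato \cite[Theorem 5.6, Proposition 8.12, Theorem 9.7]{Ka} attaches to $(c,d,r,S')$ integral classes on $Y_1(N_fq^2)$. Pushing them forward we obtain
\[
z_m\in H^1\bigl(\Q(\mu_m),H^1(\bar Y_0(N_fq^2),\Z_p(1))\bigr),
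\]
for the multiples $m$ of $p$ whose prime factors lie in $S'$. They are unramified outside $S'$ and compatible under corestriction. Let $\pi$ be a projection, given by Hecke correspondences, onto the representation of a newform $\varphi$.
For every even character $\psi$ modulo $m$,
\begin{equation}\label{kato}
\sum_{\gamma}\psi(\gamma)\exp^*(\pi z_m)^\gamma=(c^2-c\bar\psi(c))(d^2-d\bar\psi(d))\,L_{S'}(\varphi,\psi,1)\,\mathrm{per}^{-1}\bigl((\pi\delta)^+\bigr).
\end{equation}
Here $\gamma$ runs over $\Gal(\Q(\mu_m)/\Q)$, the function $L_{S'}$ has the Euler factors at $S'$ removed, and $\mathrm{per}$ is the period map to the plus part of Betti cohomology.

Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension. Let $\mathbf T_n$ be the twist of $\T_n$ by the tautological character of the quotient $\Delta_n\times\Gamma$ of $\Gal(\Q(\mu_{qp^\infty})/\Q)$.
It is a module over $\Lambda_n[\Delta_n][[\Gamma]]$. We use the variable $u$ for the new copy of $\Delta_n$ and the usual variable $s$ for $\Gamma$. Applying $\Xi_n$ to Kato's classes gives integral classes
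\[
\bz_n\in H^1(G_n,\mathbf T_n),\qquad\bz_n^K\in H^1(G_n,\T_n\otimes\chi_K).
\]
Since $p$ splits in $K$, we may define
\[
\cZ=\lim_n\,(\bz_n|_{u=0,\,s=1},\by_n)_p,\qquad\cZ^K=\lim_n\,(\bz_n^K,\by_n)_p\qquad\text{in }\Q_p[[t]].
\]
Let $\cI,\cI^K\in F[[t]]$ be the limits of $\cI_n$ and $\cI_n^K$. Then $\cI(0)=0$ and $\cI^K(0)=\mathcal A$.

\begin{lemma}\label{identity}
There is $\mathcal J\in F[[t]]$ with $\mathcal J(0)\in\bar\Q^\times$ such that $\cI^2\,\mathcal J\,\cZ^K=(\cI^K)^2\,\cZ$.
\end{lemma}

\begin{proof}
By \eqref{kato}, at a character $\chi\neq1$ the two local pairings are the same multiple of $L_{S'}(f_\chi,1)$ and of $L_{S'}(f_\chi,\chi_K,1)$. The omitted Euler factors agree at the primes that split in $K$.
The other primes of $S'$ do not divide $N_fq$, and their Euler factors are polynomials in $a_\ell(f_\chi)$ which do not vanish. Absorb them into $J$ and clear denominators.

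Proposition \ref{ichino}(ii) now becomes a polynomial identity between $\cI_n$, $\cI_n^K$, the $\mathbf a_\ell$ and the two local pairings. It also holds at $\chi=1$, where both sides vanish because $L(E,1)=0$. Pass to the limit.
\end{proof}

Let $\mathrm{Col}$ be the Coleman map of $E$ on $H^1(\Q_p,T^-\otimes\Z_p[[\Gamma]])$. At $s=1$ it equals $(1-\alpha_f^{-1})(1-\alpha_f/p)^{-1}\exp^*$.

As $q\equiv1\pmod A$, the three degeneracy maps in \eqref{sharp} have the same effect on $\{r,\infty\}$. Thus $f^\sharp\delta=(a-2+(q-1)b)f_{v_0}\delta$. This scalar tends to $\tr\sigma-2$, and the Euler factor
at $q$ tends to $2-\tr\sigma$, both for the trivial character and for $\chi_K$. Put $\varepsilon=(\tr\sigma-2)^2\neq0$, the trace being taken on $T$. Now $L(E,\chi_K,1)$ is a non-zero algebraic multiple of the real period of $E$.
So \eqref{kato} and the interpolation property of $L_p(E,s)$ (cf.\ \cite[Theorem 16.6]{Ka}) give
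\begin{equation}\label{eps}
\lim_n\mathrm{Col}(\partial_p\bz_n|_{t=u=0})=\varepsilon(s)L_p(E,s)\quad\text{with }\varepsilon(1)\sim\varepsilon,\qquad\cZ^K(0)\sim\varepsilon\log y.
\end{equation}

\subsection{From the tame variable to the cyclotomic one}
The variable $u$ has played no role so far. It was introduced in order to prove the divisibility \eqref{div} below.

\begin{proposition}\label{leading}
We have $\cZ=\nu t^2+O(t^3)$, where $\nu\sim\varepsilon\,\sS_p\,\langle P,Q\rangle_t^2\,\log y$.
\end{proposition}

\begin{proof}
Consider the morphism
\[
\partial_p:R\Gamma(G_n,\mathbf T_n)\longrightarrow R\Gamma(\Q_p,\mathbf T_n^-),
\]
whose fibre is the Selmer complex $C(\mathbf T_n)$. Both complexes are perfect and commute with base change \cite{Nek}. At $t=u=0$ they become the complexes of $T\otimes\Z_p[[\Gamma]]$ for $G_S$ and of $T^-\otimes\Z_p[[\Gamma]]$ for $G_p$.
Indeed, allowing ramification at $q$ changes nothing, because $q\equiv1\pmod p$ and $\Fr_q-1$ is invertible on $E[p]$.

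The minimal free models therefore have ranks independent of $n$. We can represent the differentials and $\partial_p$ by matrices which reduce to fixed ones at $t=u=0$. Take the limit of these matrices, of a vector representing $\bz_n$,
and of a linear form representing $(\ \cdot\ ,\by_n)_p$. Then extend scalars to
\[
\mathcal R=\Q_p[[t,u,s-1]]
\]
and discard acyclic summands.

The cohomology of $V_f^-$ over $\Q_p$ is a line in degree one. So the local complex becomes a free module $\mathcal R\mathbf e$ in degree one, with $\exp^*\mathbf e\neq0$ at the origin. By Poitou--Tate duality, $H^2(G_S,V_f)$ is dual to the line $\Q_px_0$.
By the Euler characteristic formula, $H^1(G_S,V_f)=\Sel(V_f)$. So the global complex becomes
\[
(a_1,a_2):\mathcal R^2\longrightarrow\mathcal R,
\]
where we use a basis of $\mathcal R^2$ lifting $(x_0,y)$.

The Selmer complex is given by the $2\times2$ matrix $\mathbf A$ whose rows are $(a_1,a_2)$ and $\partial_p$. It vanishes at the origin, and its linear terms are the Bockstein pairings. By \S\ref{sec:bock}, the coefficients of $t$ and $u$ are
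$\langle\ ,\ \rangle_t$ and $\pm\langle\ ,\ \rangle_u$. The first row corresponds to pairing with $x_0$. Thus, up to a common non-zero scalar,
\[
a_1\equiv\pm\langle x_0,x_0\rangle_u\,u,\qquad a_2\equiv\langle y,x_0\rangle_t\,t\pm\langle y,x_0\rangle_u\,u
\]
modulo $s-1$ and terms of degree two. By \eqref{generic}, $a_1$ and $a_2$ are part of a regular system of parameters of $\mathcal R$. The kernel of $(a_1,a_2)$ is therefore generated by $(a_2,-a_1)$.
The limit $\bz$ of the $\bz_n$ lies in this kernel, and so
\begin{equation}\label{div}
\partial_p\bz=\mathfrak z\cdot\det(\mathbf A)\cdot\mathbf e\qquad\text{for some }\mathfrak z\in\mathcal R.
\end{equation}

After changing $\mathfrak z$ by a unit, we may write $\mathbf A$ in bases lifting $(P,Q)$ and the dual basis. Let $\mathfrak z_0$ be the value of $\mathfrak z\exp^*\mathbf e$ at the origin.

Restrict \eqref{div} to $t=u=0$, where $\mathbf A=A_E(s)$, and apply $\mathrm{Col}$. Comparing with \eqref{eps} and \eqref{Sp}, we get $\mathfrak z_0\sim\varepsilon\sS_p$.

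Next restrict \eqref{div} to $u=0$, $s=1$, and pair with the limit of the $\by_n$. Since $\langle\ ,\ \rangle_t$ is alternating, there $\det\mathbf A=\langle P,Q\rangle_t^2\,t^2+O(t^3)$.
Hence $\nu=\mathfrak z_0\langle P,Q\rangle_t^2\log y$.
\end{proof}

\begin{corollary}\label{final}
We have $\kappa_g=c_gx_0$ with $c_g^2\sim\mathcal A^2\,\sS_p$.
\end{corollary}

\begin{proof}
By \eqref{strict}, $\kappa_g=c_gx_0$ for some $c_g\in F$. Project the classes of Proposition \ref{lift} to the trivial summand of $V_g\otimes V_h$. They satisfy
$(\bk_n,\by_n)_p=R(\boldsymbol\alpha)\,\cI_n\log(\by_n)$. Take the limit and compare the coefficients of $t$, using Lemma \ref{rubin}(ii) and \eqref{generic}. After cancelling $\log y$ we obtain
\[
-c_g\langle P,Q\rangle_t=R(\alpha_f)\,\cI'(0).
\]
Now compare the coefficients of $t^2$ in Lemma \ref{identity}. By \eqref{eps} and Proposition \ref{leading},
\[
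\cI'(0)^2\,\varepsilon\log y\ \sim\ \mathcal A^2\,\varepsilon\,\sS_p\,\langle P,Q\rangle_t^2\,\log y.
\]
The numbers $\varepsilon$, $\log y$ and $\langle P,Q\rangle_t$ are non-zero, and $R(\alpha_f)\in\bar\Q^\times$. The claim follows.
\end{proof}

Thus $c_g=b_g\sqrt{\sS_p}$, where $b_g$ is a non-zero algebraic multiple of $\mathcal A\in\bar\Q$. Together with Proposition \ref{ichino}(iii), this proves Theorem A(ii).

\end{document}
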